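\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,a4wide,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{question}{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator*{\Av}{Avg}

\begin{document}
\title[Free spaces over proper homogeneous spaces]{Approximation properties in Lipschitz-free spaces over proper homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
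\keywords{Lipschitz-free space, metric approximation property, $\pi$-property, Schauder basis, homogeneous space, finitely generated group, random graph}
\subjclass[2020]{46B28 (primary); 46B15, 22D05, 20F65, 05C80 (secondary)}

\begin{abstract}
We prove that the Lipschitz-free space over every proper homogeneous metric space has the metric approximation property. This extends the theorem of Doucha and Kaufmann on compact groups, and covers all locally compact groups with a proper compatible left-invariant metric. We also show that the approximating operators cannot always be projections: there is a group on four generators whose free space, for the word metric, fails the $\pi$-property. It therefore has neither a Schauder basis nor a finite-dimensional decomposition, which answers a question of the same authors. As an application of the method, we obtain an infinite metric space whose free space is not isomorphic to its square.
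\end{abstract}
\maketitle

\section{Introduction}

The Lipschitz-free space $\F(M)$ turns Lipschitz maps on a metric space $M$ into linear operators. Its approximation properties have been studied since Godefroy and Kalton \cite{GK} showed that a Banach space has the bounded approximation property (BAP) exactly when its free space does.

Simple size conditions on $M$ do not ensure the BAP. Godefroy and Ozawa \cite{GO} found a compact counterexample, and a recent preprint \cite{OAI} gives a uniformly discrete one. On the positive side, doubling spaces give the BAP \cite{LP}, and countable proper spaces give the metric approximation property (MAP) \cite{Dalet}. Doucha and Kaufmann \cite{DK} showed that symmetry is another sufficient condition. They proved the MAP for compact groups with any compatible left-invariant metric, for their homogeneous spaces when the metric is a quotient of a bi-invariant one, and for spheres with rotation-invariant metrics. C\'uth and Doucha \cite{CD} developed the projection method of that paper, and proposed the study of noncompact Lie groups with left-invariant metrics as a route to proper homogeneous spaces.

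Our aim is to determine how much approximation homogeneity provides. A metric space is \emph{proper} if its closed balls are compact, and \emph{homogeneous} if its isometry group acts transitively.

\begin{thmx}\label{thm:A}
If $M$ is a proper homogeneous metric space, then $\F(M)$ has the MAP. In particular, this holds for every locally compact group with a proper compatible left-invariant metric.
\end{thmx}

This contains the three results of \cite{DK} just quoted. It also applies to Carnot groups, to homogeneous Riemannian manifolds, and to their snowflakes. It answers \cite[Question 4]{DK}, on arbitrary invariant metrics on compact homogeneous spaces. It also answers \cite[Question 1]{DK}, on locally compact groups, for all proper metrics. Properness cannot be weakened to local compactness (Remark~\ref{rem:proper}).

For finitely generated groups one may hope for more than the MAP. Free spaces over shortlex combable groups have Schauder bases \cite{DK}, and those over infinite hyperbolic groups are even isomorphic to $\ell_1$ \cite{Gartland}. Question 5 of \cite{DK} asks whether there is always a basis, or at least a finite-dimensional decomposition (FDD). Either would imply the $\pi$-property, that is, approximation of the identity by uniformly bounded finite-rank \emph{projections}. We show that even this can fail, so the $\pi$-property cannot be added to the conclusion of Theorem~\ref{thm:A}.

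\begin{thmx}\label{thm:B}
There is a group $G$ generated by four elements such that, for the word metric, $\F(G)$ has the MAP but fails the $\pi$-property. In particular, $\F(G)$ has no FDD and no Schauder basis.
\end{thmx}

We know of no earlier free space that is separable, has the BAP and has no basis. Novotn\'y \cite{Nov} found an obstruction to bases of a special, retractional, form. Among general Banach spaces, Szarek \cite{Szarek} constructed one with the BAP and no basis, but it has an FDD. A space with the BAP and without the $\pi$-property was announced by Read in a manuscript which, to our knowledge, is unpublished (see \cite{Cas}). We have not seen it and do not use it.

The group is built from a random graph, which gives further examples.

\begin{thmx}\label{thm:C}
There is an infinite metric space $M$ such that $\F(M)$ has the MAP, fails the $\pi$-property, and is not isomorphic to $Y\oplus Y$ for any Banach space $Y$. One can take $M$ to be a connected locally finite graph, or a convergent sequence together with its limit.
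\end{thmx}

In particular $\F(M)$ is not isomorphic to the $\ell_1$-sum of countably many copies of itself. This answers the first part of \cite[Question 2]{AM} negatively.

Several ideas are borrowed. Convolution is used as in \cite{GK,DK}, and our cutoff is a variant of Kalton's decomposition into annuli \cite{Kalton}. The principle that operators on a random space are nearly scalar goes back to Gluskin \cite{Gluskin} and underlies \cite{Szarek}. Mankiewicz \cite{Man} used it to produce multiplicative functionals on algebras of operators. That small subsets of random graphs are sparse, and hence behave like subsets of $L_1$, is an idea from \cite{ALN,MN}. Placing a graph in a group by a small cancellation labelling is due to Gromov \cite{Gromov}, and the words we use are of the kind used by Rips \cite{Rips}.

Section~\ref{sec:prelim} fixes notation, and Section~\ref{sec:MAP} proves Theorem~\ref{thm:A}. Section~\ref{sec:graph} studies operators on the free space over the random graph and proves Theorem~\ref{thm:C}. Theorem~\ref{thm:B} is deduced in Section~\ref{sec:group}, and Section~\ref{sec:problems} lists some questions. The probabilistic estimates are proved in Appendix~\ref{app}.

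\section{Preliminaries}\label{sec:prelim}

\subsection{Lipschitz-free spaces and approximation}
Scalars are real. For a metric space $M$ with base point $0$, let $\Lip_0(M)$ be the space of Lipschitz functions vanishing at $0$, normed by the Lipschitz constant. The evaluations $\delta(x)$ span a dense subspace of its predual $\F(M)$. A Lipschitz map from $M$ to a Banach space that vanishes at $0$ extends to an operator on $\F(M)$ whose norm is the Lipschitz constant. See \cite{Weaver}.

A Banach space $X$ has the \emph{BAP} if its identity $I$ is in the strong operator closure of a bounded set of finite-rank operators. It has the \emph{MAP} if these can be taken of norm at most one, and the \emph{$\pi$-property} if they can be taken to be projections. We write $\ell_1(X)$ for the $\ell_1$-sum of countably many copies of $X$. The $\pi$-property is an isomorphic invariant, and it passes from $X$ to $\ell_1(X)$ by using diagonal projections.

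\subsection{Free spaces over weighted graphs}
Let $(V,E)$ be a connected locally finite graph, possibly with multiple edges. Each edge $e$ has a tail $e^-$, a head $e^+$ and a length $w_e>0$. Walks may traverse edges in either direction, and $V$ carries the weighted path metric. The \emph{flow} of a walk is the vector in $\R^E$ that counts, with signs, how often each edge is traversed. Put
\[
\partial e=\delta(e^-)-\delta(e^+),\qquad \nabla f(e)=f(e^-)-f(e^+),
\]
and give $\ell_1(E,w)$ the norm $\sum_e w_e|\xi_e|$. The following description is standard.

\begin{fact}\label{fact}
The operator $\partial:\ell_1(E,w)\to\F(V)$, $\xi\mapsto\sum_e\xi_e\partial e$, is a metric quotient map. Its kernel is the closed span $Z$ of the flows of closed walks.
\end{fact}

\begin{proof}
The adjoint of $\partial$ is $\nabla$, which is an isometry because $\|f\|_{\Lip}=\sup_e|\nabla f(e)|/w_e$. Its range is $Z^\perp$, since a function on $E$ is a gradient exactly when it sums to zero along closed walks.
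\end{proof}

We write $\Av$ for the uniform average over a finite set.

\section{Approximation properties of Lipschitz-free spaces over proper homogeneous spaces}\label{sec:MAP}

Let $(M,d)$ be proper and homogeneous. Give its isometry group $G$ the topology of uniform convergence on compact sets. By the Arzel\`a--Ascoli theorem, $G$ is locally compact and $\sigma$-compact, and point stabilizers are compact. By the open mapping theorem for transitive actions, the orbit maps $G\to M$ are open.

We use the Gleason--Yamabe theorem in the following form (see \cite{Tao}). \emph{For every neighbourhood $\Omega$ of the identity in a locally compact group, there are an open subgroup $G_0$ and a compact normal subgroup $K$ of $G_0$ such that $K\subseteq\Omega$ and $G_0/K$ is a Lie group.}

\subsection{Smoothing by isometries}
Averaging over isometries does not increase Lipschitz constants. The next lemma shows that a suitable average also makes compactly supported bounded functions Lipschitz, whatever the invariant metric is.

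\begin{lemma}\label{lem:smooth}
Let $\Omega$ be an open neighbourhood of the identity in $G$. There is a probability measure $\nu$ with compact support in $\Omega$ such that the operator
\[
Af(p)=\int_G f(gp)\,d\nu(g)
\]
has the following property. For each compact $S\subseteq M$ there is $C_S$ such that $\|Af\|_{\Lip}\le C_S\|f\|_\infty$ for all bounded Borel functions $f$ vanishing outside $S$.
\end{lemma}

\begin{proof}
Take $G_0$ and $K$ as above. Let $q:G_0\to L=G_0/K$ be the quotient map, which is proper, and let $\mu$ be a right Haar measure on $G_0$. Choose a smooth $\varphi_0\ge0$ on $L$ with small compact support, so that $\varphi=\varphi_0\circ q$ is supported in $\Omega$ and has integral one. Put $d\nu=\varphi\,d\mu$.

We first prove a Lipschitz estimate near a given point $p_0$. Let $H$ be its stabilizer in $G_0$. Let $\mathfrak m$ be a linear complement of the Lie algebra of the compact group $q(H)$ in the Lie algebra of $L$, with any norm. Choose $t>0$ such that $\exp\xi\notin q(H)$ whenever $\xi\in\mathfrak m$ and $0<|\xi|\le2t$. The compact set
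\[
\Sigma=q^{-1}\big(\exp\{\xi\in\mathfrak m:t\le|\xi|\le2t\}\big)
\]
misses $H$. So there is $c>0$ with $d(sp_0,p_0)\ge c$ for all $s\in\Sigma$.

Suppose that $q(s)=\exp\xi$, where $\xi\in\mathfrak m$ and $0<|\xi|\le t$. For $n=\lceil t/|\xi|\rceil$ we have $s^n\in\Sigma$, and so $c\le d(s^np_0,p_0)\le n\,d(sp_0,p_0)$. Therefore
\begin{equation}\label{eq:escape}
|\xi|\le(2t/c)\,d(sp_0,p_0).
\end{equation}
This also holds when $\xi=0$.

The set $O=q^{-1}(\exp\{\xi\in\mathfrak m:|\xi|\le t\})$ is compact, and $OH$ is a neighbourhood of the identity. Hence $Op_0$ contains a ball $B(p_0,2r)$. Given $p,p'\in B(p_0,r)$, write $p=gp_0$ and $g^{-1}p'=sp_0$, with $g,s\in O$ and $q(s)=\exp\xi$ as above. By right invariance of $\mu$ and smoothness of $\varphi_0$,
\[
|Af(p')-Af(p)|\le\|f\|_\infty\int|\varphi(hs^{-1}g^{-1})-\varphi(hg^{-1})|\,d\mu(h)\le C|\xi|\,\|f\|_\infty .
\]
Here $C$ is independent of $g,s\in O$, because the integrand vanishes outside a fixed compact set. Since $d(sp_0,p_0)=d(p,p')$, inequality \eqref{eq:escape} shows that $Af$ is $C'\|f\|_\infty$-Lipschitz on $B(p_0,r)$. Neither $r$ nor $C'$ depends on $f$.

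If $f$ vanishes outside $S$, then $Af$ vanishes outside the compact set $(\supp\nu)^{-1}S$. Cover that set by finitely many balls $B(p_0,r/2)$. The local estimates handle pairs of nearby points, and $|Af|\le\|f\|_\infty$ handles all other pairs.
\end{proof}

\subsection{The metric approximation property}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Fix $0<\eps<1$ and write $|p|=d(p,0)$. Put $\chi(p)=1$ if $|p|\le1/\eps$, and $\chi(p)=(1-\eps\log(\eps|p|))_+$ otherwise. The support $S$ of $\chi$ is compact. Let $f\in\Lip_0(M)$ have norm at most one. For $0<|p|\le|p'|$,
\[
|(\chi f)(p)-(\chi f)(p')|\le d(p,p')+\eps|p|\log(|p'|/|p|)\le(1+\eps)d(p,p').
\]
The case $p=0$ is clear, so $\|\chi f\|_{\Lip}\le1+\eps$.

Apply Lemma~\ref{lem:smooth} with $\Omega=\{g:d(gp,p)<\eps\text{ whenever }|p|\le1/\eps\}$. Choose $0<\eta\le\eps$ with $C_S\eta\le\eps$. Partition $S$ into finitely many nonempty Borel sets $S_i$ of diameter at most $\eta$, and pick $p_i\in S_i$. Define
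\[
Df=\sum_i\chi(p_i)f(p_i)1_{S_i},\qquad Tf=ADf-(ADf)(0).
\]
Since $\|Df-\chi f\|_\infty\le2\eta$, we have
\[
\|Tf\|_{\Lip}\le\|A(\chi f)\|_{\Lip}+2C_S\eta\le1+3\eps .
\]
For $|p|\le1/\eps$ we also have $|ADf(p)-f(p)|\le4\eps$, and hence $|Tf(p)-f(p)|\le8\eps$.

The operator $T$ has the form $f\mapsto\sum_if(p_i)g_i$ with $g_i\in\Lip_0(M)$. It is therefore the adjoint of a finite-rank operator $T_\eps$ on $\F(M)$. We have shown that $\|T_\eps\|\le1+3\eps$ and that $\|T_\eps\delta(p)-\delta(p)\|\le8\eps$ for $|p|\le1/\eps$. So the contractions $T_\eps/(1+3\eps)$ converge strongly to the identity as $\eps\to0$.
\end{proof}

\begin{remark}\label{rem:proper}
According to \cite{OAI}, there is a countable uniformly discrete space $N$ such that $\F(N)$ fails the BAP. Let $H$ be the additive subgroup of $\F(N)$ generated by $\delta(N)$, with the norm metric. Testing against indicators of points shows that $H$ is uniformly discrete, hence locally compact. The linearizations of $\delta:N\to H$ and of the inclusion $H\to\F(N)$ factor the identity of $\F(N)$ through $\F(H)$. So $\F(H)$ fails the BAP, and \cite[Question 1]{DK} has a negative answer for nonproper metrics. Only this remark depends on \cite{OAI}.
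\end{remark}

\section{Lipschitz-free spaces over a random graph}\label{sec:graph}

Our graph consists of finite levels, with random edges between consecutive levels. To an operator $T$ on its free space we attach a number $\tau_k(T)$ at each high level $k$. This number is almost multiplicative in $T$ and varies slowly with $k$. For a projection it must therefore stay near $0$ or stay near $1$. A finite-rank approximation of the identity, however, has to pass from $1$ to $0$.

\subsection{The graph}
For $j\ge1$ put
\[
N_j=j^3,\qquad\lambda_j=\log(j+2),\qquad D_j=\lceil\lambda_j^{50}\rceil .
\]
Let $V$ be the disjoint union of sets $V_j$ of size $N_j$, called \emph{levels}. Each $v\in V_j$ is the tail of $D_j$ edges, whose heads are chosen uniformly in $V_{j+1}$. All choices are independent. Let $E_j$ be the set of edges with tail in $V_j$, let $E=\bigcup_jE_j$, and let $\Gamma=(V,E)$.

We write $\dist$ for the unweighted, undirected distance in $\Gamma$, and $\dist_J$ for the distance after a set $J$ of edges has been deleted. For an integer $\rho\ge1$ put
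\[
\kappa_x^\rho(y)=(\rho-\dist(x,y))_+,\qquad\kappa_x^{\rho,J}(y)=(\rho-\dist_J(x,y))_+ .
\]
When $J=\{e\}$ we write $\kappa_x^{\rho,e}$. A set of vertices \emph{spans} the edges that have both ends in it.

\begin{proposition}\label{prop:random}
Almost surely there is $j_0$ such that the following hold for all $j\ge j_0$.
\begin{enumerate}
\item[(G1)] Each vertex of $V_{j+1}$ is the head of at most $6D_j$ edges.
\item[(G2)] For every $f:V_j\cup V_{j+1}\to\ell_1$,
\[
\Av_{v\in V_j,\,z\in V_{j+1}}\|f(v)-f(z)\|\le2\Av_{e\in E_j}\|f(e^-)-f(e^+)\| .
\]
\item[(G3)] Let $A\subseteq V_j$, and let $A^+$ be the set of heads of edges with tail in $A$. If $|A^+|\le N_{j+1}/2$, then $|A^+|\ge\sqrt{D_j}\,|A|$.
\item[(G4)] Let $t$ be an integer with $12\le t\le\lambda_j$. Every $A\subseteq V_j\cup\dots\cup V_{j+t}$ with $|A|\le N_jD_j^{-t/3}$ spans at most $(1+36/t)|A|$ edges.
\item[(G5)] Let $H_j=\bigcup\{V_i:i\le2\exp(\lambda_j^8)\}$. For all integers $1\le\rho\le\lambda_j^4$ and all maps $x:V_j\to H_j$, $y:V_{j+1}\to H_j$ and $\sigma:V_j\cup V_{j+1}\to\{\pm1\}$,
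\[
\Big|\Av_{e\in E_j}\sigma(e^-)\Big[\sigma(e^+)\kappa^{\rho,e}_{x(e^-)}(y(e^+))-\Av_{z\in V_{j+1}}\sigma(z)\kappa^{\rho,e}_{x(e^-)}(y(z))\Big]\Big|\le\frac1{\lambda_j}.
\]
\end{enumerate}
\end{proposition}

The proof is in Appendix~\ref{app}. We fix such a graph and take $j_0$ sufficiently large.

Start from a vertex of $V_j$, $j\ge j_0$, and repeat the operation $A\mapsto A^+$. By (G3), the set grows by a factor of at least $\sqrt{D_j}$ at each step until it fills more than half of a level. From then on it always fills more than half, again by (G3). This happens within $\lfloor\lambda_j/2\rfloor$ steps. Two sets that each fill more than half of a level intersect, so
\begin{equation}\label{eq:diam}
\dist(v,v')\le\lambda_j\qquad(v,v'\in V_j,\ j\ge j_0).
\end{equation}
In particular $\Gamma$ is connected.

Fix $\gamma\in\R$ and put $w_j=j^\gamma$. Write $w_e=w_v=w_j$ for $e\in E_j$ and $v\in V_j$. Let $M_\gamma$ be $V$ with the path metric for the lengths $w_e$, based at the single vertex of $V_1$. Put $X=\F(M_\gamma)$. In the rest of this section, $C$ denotes constants that depend only on $\Gamma$ and $\gamma$. The threshold in ``for large $k$'' also depends only on these.

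Define
\[
u_j=\Av_{v\in V_j}\delta(v),\qquad m_v=\delta(v)-u_{j+1}\quad(v\in V_j).
\]
For all $j$, all $v\in V_j$ and all $z\in V_{j+1}$,
\begin{equation}\label{eq:basic}
\|m_v\|\le C\lambda_jw_j,\qquad\|\delta(z)-u_{j+1}\|\le C\lambda_jw_j,\qquad\|u_j-u_{j+1}\|\le Cw_j .
\end{equation}
The first two bounds follow from \eqref{eq:diam}, and the third from (G2) applied to real Lipschitz functions. The finitely many levels below $j_0$ only affect $C$.

For an operator $S$ defined on $X$, put
\[
|S|_k=\frac1{w_k}\Av_{e\in E_k}\|S\partial e\|\le\|S\| .
\]
By (G2), every operator $L:X\to\ell_1$ satisfies
\begin{equation}\label{eq:poincare}
\Av_{v\in V_k}\|Lm_v\|\le2w_k|L|_k\qquad(k\ge j_0).
\end{equation}

\subsection{Factoring through $\ell_1$}
We want to apply \eqref{eq:poincare} to Lipschitz functions that are nearly constant on half of each level. The next lemma allows this. It is essential that its constant does not depend on $U$.

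\begin{lemma}\label{lem:factor}
Let $U\subseteq V$ contain at least half of each level. There is an operator $L_U:X\to\ell_1$ with $\|L_U\|\le C$ and the following property. If $f\in\Lip_0(M_\gamma)$ satisfies $\|f\|_{\Lip}\le1$ and $|\langle m_v,f\rangle|\le w_v$ for all $v\in U$, then $f=L_U^*g$ for some $g\in\ell_\infty$ with $\|g\|_\infty\le C$.
\end{lemma}

\begin{proof}
By \eqref{eq:basic}, we may add the levels below $j_0$ to $U$ at the cost of a constant. Let $h(v)=\dist(v,U)$. By \eqref{eq:diam}, $h\le\lambda_j$ on $V_j$. For $n\ge1$ put $A_n=\{v:h(v)\ge40n\}$.

\medskip\noindent\textbf{Claim 1.} Every finite $A\subseteq A_n$ spans at most $(1+1/n)|A|$ edges.

\smallskip
Let $t=40n$. The set $\{h\ge1\}$ contains at most half of each level, and $h$ changes by at most one along an edge. Applying (G3) $t-1$ times gives
\[
|V_j\cap A_n|\le D_j^{-(t-1)/2}N_{j+t-1}.
\]
Choose a residue class modulo $t$ such that the sets $E_j$ with $j$ in that class contain at most a fraction $1/t$ of the edges spanned by $A$. Deleting those edges splits $A$ into blocks with no edges between them, each contained in $t$ consecutive levels.

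Let $A'$ be a nonempty block, and let $V_j$ be the lowest level it meets. Then $j\ge j_0$, $t\le\lambda_j$, and
\[
|A'|\le tN_{j+2t}D_j^{-(t-1)/2}\le N_jD_j^{1-(t-1)/2}\le N_jD_j^{-t/3}.
\]
So (G4) applies to each block. It follows that $A$ spans at most $\frac{t+36}{t-1}|A|\le(1+1/n)|A|$ edges, as claimed.

\medskip\noindent\textbf{Claim 2.} For each $v$ there is a convex combination $\Phi(v)$ of flows of walks from $v$ to $U$, each with at most $2h(v)$ steps, such that $\|\Phi(v)-\Phi(v')\|_1\le C$ for adjacent $v,v'$. Here $\|\cdot\|_1$ is the unweighted norm.

\smallskip
Fix $n$ and a finite $A\subseteq A_n$. By Claim 1 and Hall's theorem, $n$ copies of each edge spanned by $A$ can be assigned to its endpoints so that no vertex receives more than $n+1$ copies. This defines a bipartite multigraph between edges and vertices, of maximum degree at most $n+1$. By K\H{o}nig's edge colouring theorem it splits into $n+1$ matchings.

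Thus, for each $i\in\{0,\dots,n\}$, every vertex selects at most one incident edge spanned by $A$, and every such edge is selected for at least $n$ values of $i$. Since $\Gamma$ is locally finite, a diagonal argument gives selections with these properties on all of $A_n$.

Fix a shortest path from each vertex to $U$. For $v\in A_n$, follow the $i$-th selection for $l$ steps, staying put at a vertex that selects nothing, and then follow the fixed path to $U$. Let $\omega_{i,l}(v)$ be the flow of this walk, which has at most $h(v)+2l$ steps. Put
\[
\Phi_n(v)=\Av_{0\le i\le n}\ \Av_{0\le l<n}\omega_{i,l}(v).
\]

Let $e$ join $v,v'\in A_n$. If $v$ selects $e$ for the index $i$, then $\omega_{i,l+1}(v)=\pm1_e+\omega_{i,l}(v')$. The sum over $l$ then telescopes, so the two averages over $l$ differ in norm by at most $Ch(v)/n$. The same holds if $v'$ selects $e$. At most one index $i$ remains, and it contributes at most $Ch(v)/(n+1)$. Hence
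\begin{equation}\label{eq:Phin}
\|\Phi_n(v)\|_1\le2h(v),\qquad\|\Phi_n(v)-\Phi_n(v')\|_1\le Ch(v)/n .
\end{equation}

For $n\in\{1,2,4,\dots\}$, let $\theta_n$ be the continuous function that vanishes outside $(50n,200n)$, equals $1$ at $100n$, and is affine on the two intervals in between. These functions sum to one on $[100,\infty)$. Put $\theta_0=1-\sum_n\theta_n$, and let $\Phi_0(v)$ be the flow of the fixed path from $v$. Define
\[
\Phi(v)=\sum_{n\in\{0,1,2,4,\dots\}}\theta_n(h(v))\Phi_n(v).
\]
For adjacent $v,v'$, only boundedly many indices contribute to $\Phi(v)$ or $\Phi(v')$. If $n\ge1$ contributes, both vertices lie in $A_n$ and have $h\le201n$. Since $\theta_n$ is $1/(50n)$-Lipschitz, \eqref{eq:Phin} bounds its contribution to $\|\Phi(v)-\Phi(v')\|_1$ by $C$. The terms with $n=0$ have norm at most $100$. This proves Claim 2.

\medskip
Let $\nu(v)\in\ell_1(U)$ be the distribution of the endpoints of the walks that make up $\Phi(v)$. Every function $F$ on $V$ satisfies
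\begin{equation}\label{eq:reproduce}
F(v)=\sum_{e\in E}\Phi(v)_e\nabla F(e)+\sum_{y\in U}\nu(v)_yF(y).
\end{equation}
Taking $|F|\le1$ shows that $\|\nu(v)-\nu(v')\|_1\le C$ for adjacent $v,v'$. For $v\in V_j$ define
\[
\Psi(v)=\Big((w_e\Phi(v)_e)_{e\in E},\ (w_y\nu(v)_y)_{y\in U},\ (w_i1_{i<j})_{i\ge1}\Big)\in\ell_1(E\sqcup U\sqcup\N).
\]
The walks from $v$ have at most $2\lambda_j$ steps, so the weights they meet are at most $Cw_j$. Hence $\|\Psi(e^-)-\Psi(e^+)\|\le Cw_e$ for every edge $e$. Let $L_U$ be the linearization of $\Psi-\Psi(0)$.

Given $f$ as in the statement, put $F(v)=\langle m_v,f\rangle$. For $v\in V_j$,
\[
f(v)=F(v)+\langle u_2,f\rangle+\sum_{i<j}\langle u_{i+2}-u_{i+1},f\rangle .
\]
By \eqref{eq:reproduce}, $f=L_U^*g$, where the three parts of $g$ are $\nabla F(e)/w_e$, $F(y)/w_y$ and $\langle u_{i+2}-u_{i+1},f\rangle/w_i$. They are bounded by $C$, by the hypothesis and the last bound in \eqref{eq:basic}.
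\end{proof}

\subsection{Almost multiplicative functionals}
For large $k$ put
\[
R_k=\lfloor\lambda_k^{1/4}\rfloor,\qquad W_k=\bigcup_{|i-k|\le2R_k}V_i,\qquad B_k=\bigcup_{k/2\le i\le2k}V_i .
\]
Edges that meet $B_k$ have lengths comparable to $w_k$. So the operator $Q_k:X\to\ell_1(B_k)$ given by $Q_k\mu=(\langle\mu,1_y\rangle)_{y\in B_k}$ has norm at most $C/w_k$. We have $\langle\mu,g\rangle=\langle Q_k\mu,g\rangle$ whenever $g$ is supported in $B_k$.

Let $x\in W_k$ and $\rho\le R_k^2$. Then $\kappa_x^\rho$ is supported in $B_k$, and $\|\kappa_x^\rho\|_{\Lip}\le C/w_k$. By (G1), its support has at most $(7D_{2k})^\rho=k^{o(1)}$ points. Hence, for large $k$,
\begin{equation}\label{eq:small}
0\le\langle u_i,\kappa_x^\rho\rangle\le1\qquad\text{for all }i.
\end{equation}

For an operator $T$ on $X$ define
\[
\tau_k(T)=\frac1{R_k}\Av_{x\in V_k}\langle Tm_x,\kappa_x^{R_k}\rangle .
\]

\begin{proposition}\label{prop:tau}
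There are numbers $\eps_k\to0$ such that, for large $k$ and all operators $S,T$ on $X$:
\begin{enumerate}[(a)]
\item $|\tau_k(S)|\le C|S|_k$;
\item $|\tau_k(I)-1|\le\eps_k$, and $\tau_k(S)=0$ if the range of $S$ lies in the span of $\{\delta(v):v\notin B_k\}$;
\item $|\tau_{k+1}(T)-\tau_k(T)|\le\eps_k\|T\|$;
\item $|\tau_k(TS)-\tau_k(T)\tau_k(S)|\le\eps_k\|T\|\,|S|_k$.
\end{enumerate}
\end{proposition}

The seminorm $|S|_k$ in (d), in place of $\|S\|$, is what will let us pass to $\ell_1(X)$.

We need two lemmas. Fix $T$ with $\|T\|\le1$. By Fact~\ref{fact}, for each edge $e$ we can write
\begin{equation}\label{eq:lift}
T\partial e=\sum_{e'}a(e,e')\,\partial e',\qquad\sum_{e'}|a(e,e')|w_{e'}\le2w_e .
\end{equation}
Put $a_e=a(e,e)$, so that $|a_e|\le2$. Let $a(v)$ be the average of $a_e$ over the edges with tail $v$. These numbers do not depend on $k$.

\begin{lemma}\label{lem:rigid}
Let $k$ be large, let $\lambda_j^8\ge\lambda_k$, and let $1\le\rho\le R_k^2$. Then
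\[
\Av_{v\in V_j}\max_{x\in W_k}\big|\langle Tm_v,\kappa_x^\rho\rangle-a(v)\kappa_x^\rho(v)\big|\le Cw_j/w_k .
\]
\end{lemma}

\begin{proof}
The hypotheses give $j\ge j_0$, $\rho\le\lambda_j^4$ and $B_k\subseteq H_j$, so (G5) is available. For each $v\in V_j$, choose a maximizer $x(v)$, and let $\sigma(v)$ be the sign of the expression there. Put $g_v=\kappa^\rho_{x(v)}$. For an edge $e$ with tail $v$, put $g_e=\kappa^{\rho,e}_{x(v)}$. Then $0\le g_e\le g_v$.

The function $g_e$ is supported in $B_k$, and changes by at most one along every edge other than $e$. By \eqref{eq:lift},
\[
\langle T\partial e,g_e\rangle=a_e\big(g_e(v)-g_e(e^+)\big)+r_e,\qquad|r_e|\le Cw_j/w_k .
\]
Put $\varphi(z)=Q_kT(\delta(z)-u_{j+1})$ for $z\in V_{j+1}$. Since $m_v=\partial e+\delta(e^+)-u_{j+1}$, we obtain
\begin{equation}\label{eq:split}
\begin{split}
\langle Tm_v,g_v\rangle-a_eg_v(v)={}&\langle Q_kTm_v,g_v-g_e\rangle-a_e(g_v-g_e)(v)\\
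&-a_eg_e(e^+)+\langle\varphi(e^+),g_e\rangle+r_e .
\end{split}
\end{equation}
Multiply by $\sigma(v)$ and average over $e\in E_j$. The left side becomes the quantity to be estimated. We show that each of the first four terms on the right contributes at most $Cw_j/w_k$.

A shortest path from $x(v)$ to a vertex $y$ contains at most two edges with tail $v$. So for every $y$,
\[
\Av_{e:\,e^-=v}(g_v-g_e)(y)\le2\rho/D_j\le1/\lambda_j .
\]
By \eqref{eq:basic}, $\|Q_kTm_v\|_1\le C\lambda_jw_j/w_k$, and this handles the first term. The second term contributes at most $2$. It vanishes unless $V_j\subseteq B_k$, and in that case $w_j$ and $w_k$ are comparable.

The third term vanishes unless $V_{j+1}\subseteq B_k$. In that case the weights are again comparable. Apply (G5) with $y(z)=z$ and all signs positive. Together with \eqref{eq:small}, it gives $\Av_eg_e(e^+)\le2$.

For the fourth term, consider the expression
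\[
\Av_{e\in E_j}\sigma(e^-)\Big[\langle\psi(e^+),g_e\rangle-\Av_{z\in V_{j+1}}\langle\psi(z),g_e\rangle\Big],
\]
which is linear in $\psi:V_{j+1}\to\ell_1(B_k)$. By (G5), its absolute value is at most $1/\lambda_j$ when each $\psi(z)$ is a signed unit coordinate vector. By convexity, the same holds whenever $\|\psi(z)\|_1\le1$ for all $z$. Now $\Av_z\varphi(z)=0$, and $\|\varphi(z)\|_1\le C\lambda_jw_j/w_k$ by \eqref{eq:basic}. So the fourth term also contributes at most $Cw_j/w_k$.
\end{proof}

\begin{lemma}\label{lem:constant}
For large $k$ and $|j-k|\le R_k$, we have $\Av_{v\in V_j}|a(v)-\tau_k(T)|\le C/R_k$.
\end{lemma}

\begin{proof}
Write $R=R_k$ and $\rho=R^2$. For $v\in W_k$ put $b(v)=\rho^{-1}\langle Tm_v,\kappa_v^\rho\rangle$. Let $|j-k|\le R$. Taking $x=v$ in Lemma~\ref{lem:rigid} gives $\Av_{V_j}|b-a|\le C/\rho$.

For $e\in E_j$ with tail $v$ and head $z$,
\[
\rho\,(b(v)-b(z))=\langle Q_kTm_v,\kappa_v^\rho-\kappa_z^\rho\rangle+\langle T(\partial e-u_{j+1}+u_{j+2}),\kappa_z^\rho\rangle .
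\]
The second term is bounded by $C$, by \eqref{eq:basic}. The first is bounded by $\|Q_kTm_v\|_1$, whose average is at most $C$ by \eqref{eq:poincare}. So (G2) gives
\[
\Av_{v\in V_j,\,z\in V_{j+1}}|b(v)-b(z)|\le C/\rho .
\]
Let $\beta_j=\Av_{V_j}b$. Then $|\beta_j-\beta_{j+1}|\le C/\rho$ and $\Av_{V_j}|b-\beta_{j+1}|\le C/\rho$. Summing over at most $R+1$ levels, we get $\Av_{V_j}|a-\beta_k|\le C/R$.

Finally, Lemma~\ref{lem:rigid} with radius $R$ and $j=k$ gives $|\tau_k(T)-\Av_{V_k}a|\le C/R$. Hence $|\tau_k(T)-\beta_k|\le C/R$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:tau}]
We have $|\tau_k(S)|\le\Av_{x\in V_k}\|Q_kSm_x\|_1$, so (a) follows from \eqref{eq:poincare}. Part (b) follows from \eqref{eq:small} and the fact that the test functions are supported in $B_k$.

For (c) and (d), assume $\|T\|\le1$ and write $R=R_k$. By Lemma~\ref{lem:constant}, both $\tau_k(T)$ and $\tau_{k+1}(T)$ are within $C/R$ of $\Av_{V_{k+1}}a$. This proves (c).

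For $x\in V_k$ put $\kappa_x=\kappa_x^R$ and
\[
f_x=w_k\big(T^*\kappa_x-\tau_k(T)\kappa_x\big).
\]
Then $\|f_x\|_{\Lip}\le C$. We claim that for every $j\ge1$,
\begin{equation}\label{eq:flat}
\Av_{v\in V_j}\max_{x\in V_k}|\langle m_v,f_x\rangle|\le C\sqrt R\,w_j .
\end{equation}
If $\lambda_j^8<\lambda_k$, then $\lambda_j\le2\sqrt R$, and \eqref{eq:flat} follows from \eqref{eq:basic}. Otherwise write
\[
\frac{\langle m_v,f_x\rangle}{w_k}=\big(\langle Tm_v,\kappa_x\rangle-a(v)\kappa_x(v)\big)+\big(a(v)-\tau_k(T)\big)\kappa_x(v)+\tau_k(T)\langle u_{j+1},\kappa_x\rangle .
\]
Lemma~\ref{lem:rigid} controls the first term. The other two vanish unless $|j-k|\le R$. In that case $w_j$ and $w_k$ are comparable, and these terms contribute at most $C$, by Lemma~\ref{lem:constant}, the bound $\kappa_x\le R$, and \eqref{eq:small}. This proves \eqref{eq:flat}.

By Markov's inequality, there is a set $U$ containing at least half of each level such that $|\langle m_v,f_x\rangle|\le C\sqrt R\,w_v$ for all $v\in U$ and all $x\in V_k$. Lemma~\ref{lem:factor} gives $f_x=L_U^*g_x$ with $\|g_x\|_\infty\le C\sqrt R$. The operator $L_U$ is the same for all $x$. Applying \eqref{eq:poincare} to $L_US$, we get
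\begin{align*}
|\tau_k(TS)-\tau_k(T)\tau_k(S)|&=\frac1{Rw_k}\Big|\Av_{x\in V_k}\langle Sm_x,f_x\rangle\Big|\\
&\le\frac C{\sqrt R\,w_k}\Av_{x\in V_k}\|L_USm_x\|\le\frac C{\sqrt R}|S|_k .
\end{align*}
So we may take $\eps_k=CR_k^{-1/2}$.
\end{proof}

\subsection{Applications}

\begin{theorem}\label{thm:nopi}
For every $\gamma\in\R$, the space $\ell_1(\F(M_\gamma))$ fails the $\pi$-property.
\end{theorem}

\begin{proof}
An operator $P$ on $\ell_1(X)$ has matrix entries $P_{rs}:X\to X$, and $\sum_r|P_{rs}|_k\le\|P\|$ for each $s$. By Proposition~\ref{prop:tau}(a), the scalar matrix
\[
\Theta_k(P)=\big(\tau_k(P_{rs})\big)_{r,s}
\]
is an operator on $\ell_1$ of norm at most $C\|P\|$. Part (a) also shows that $\tau_k$ is continuous in the strong operator topology.

Now let $P$ be a finite-rank projection with $\|P\|\le K$, where $K\ge1$, and write $\Theta_k=\Theta_k(P)$. Given signs $\sigma_r$, put $T_s=\sum_r\sigma_rP_{rs}$. Then $\|T_s\|\le K$, and $P^2=P$ gives $T_s=\sum_tT_tP_{ts}$. Both series converge strongly. By (d),
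\[
\Big|\sum_r\sigma_r(\Theta_k-\Theta_k^2)_{rs}\Big|=\Big|\sum_t\big(\tau_k(T_tP_{ts})-\tau_k(T_t)\tau_k(P_{ts})\big)\Big|\le\eps_kK^2 .
\]
The norm of an operator on $\ell_1$ is the supremum of the norms of its columns. Taking the supremum over signs and columns, and also applying (c) to $T_s$, we obtain
\begin{equation}\label{eq:Theta}
\|\Theta_k-\Theta_k^2\|\le\eps_kK^2,\qquad\|\Theta_{k+1}-\Theta_k\|\le\eps_kK .
\end{equation}
Moreover $\|\Theta_k\|\to0$. Indeed, $P$ is a norm limit of operators $P'$ whose ranges involve only finitely many coordinates and finitely many vectors $\delta(v)$. For each such $P'$, part (b) gives $\Theta_k(P')=0$ eventually.

Choose a large $k_0$, independent of $P$, such that $\eps_kK^2<3/16$ for all $k\ge k_0$. For these $k$, the first inequality in \eqref{eq:Theta} gives $\|\Theta_k\|-\|\Theta_k\|^2<3/16$, so $\|\Theta_k\|\notin[1/4,3/4]$. By the second, consecutive norms differ by less than $1/2$. Since the norms tend to zero, they are all below $1/4$. In particular,
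\[
|\tau_{k_0}(P_{11})|<1/4
\]
for every finite-rank projection $P$ of norm at most $K$. But $\tau_{k_0}(I)>3/4$. By strong continuity of $\tau_{k_0}$, the identity is not in the strong closure of these projections.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
The space $M_0$ is a connected locally finite graph. In $M_{-2}$, the diameter of $\bigcup_{i\ge j}V_i$ tends to zero, by \eqref{eq:diam} and the convergence of $\sum_ii^{-2}$. So the completion of $M_{-2}$, which has the same free space, is a convergent sequence with its limit.

Free spaces over countable proper metric spaces have the MAP \cite{Dalet}. Hence in both cases $X$ has the MAP. By Theorem~\ref{thm:nopi}, it fails the $\pi$-property.

Let $\tau$ be the pointwise limit of $\tau_k$ along a free ultrafilter. By Proposition~\ref{prop:tau}, it is a multiplicative linear functional on the operators on $X$, with $\tau(I)=1$. If $X$ were isomorphic to $Y\oplus Y$, the two off-diagonal matrix units would give operators with $S^2=T^2=0$ and $ST+TS=I$. Then $\tau(S)=\tau(T)=0$, and so $\tau(I)=0$, a contradiction.
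\end{proof}

\section{Lipschitz-free spaces over finitely generated groups}\label{sec:group}

We now realize $\ell_1(\F(M_5))$ as the free space over a group, by replacing each edge of $\Gamma$ with a long word. In the free group on $a,b$, let
\[
y_i=ab^{100i+1}ab^{100i+2}\cdots ab^{100i+100}a\qquad(i\ge1).
\]
The length of $y_i$ is between $10^4i$ and $2\cdot10^4i$. Let $\mathcal T$ be the edge set of the Cayley tree. Let $\mathcal P$ be the family of all paths in that tree, with any starting point, that are labelled by some $y_i$. We write $|p|$ for the length of $p\in\mathcal P$ and $1_p$ for the indicator of its edges.

\begin{lemma}\label{lem:tree}
The operator $\iota_0:\ell_1(\mathcal P)\to\ell_1(\mathcal T)$ that sends the $p$-th unit vector to $1_p/|p|$ has a bounded left inverse.
\end{lemma}

\begin{proof}
The common edges of two distinct paths $p,p'\in\mathcal P$ form a segment. Both paths traverse it in the same direction, because the words are positive. Its label contains at most one letter $a$, since a subword $ab^ma$ determines both $i$ and its position in $y_i$. A subword of $y_i$ with at most one $a$ has length at most $401i$. So the segment has at most $\min(|p|,|p'|)/20$ edges.

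Root the tree at the identity. The vertex of $p$ nearest the root divides $p$ into at most two arms. Number the edges of each arm $1,2,\dots$, starting from that vertex. Call an edge \emph{deep in $p$} if its number exceeds $|p|/20$. At most $|p|/10$ edges of $p$ are not deep.

Suppose that an edge has number $r$ in $p$ and number $r'$ in $p'\ne p$. Then the $\min(r,r')$ edges leading from it towards the root, itself included, belong to both paths. Hence no edge is deep in two different paths.

Define $Q:\ell_1(\mathcal T)\to\ell_1(\mathcal P)$ by letting $(Q\xi)_p$ be the sum of $\xi$ over the deep edges of $p$. Then $\|Q\|\le1$. In each column of $Q\iota_0$, the diagonal entry lies in $[9/10,1]$, and the other entries are nonnegative with sum at most $1/10$. So $\|Q\iota_0-I\|\le1/5$, and $(Q\iota_0)^{-1}Q$ is a left inverse.
\end{proof}

\begin{theorem}\label{thm:group}
There is a group $G$ on four generators such that $\F(G)$ is isomorphic to $\ell_1(\F(M_5))$.
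\end{theorem}

\begin{proof}
Choose an integer $c$ with $|E_j|\le cj^4$ for all $j$. There is an injection $i:E\to\N$ with $cj^5\le i(e)<c(j+1)^5$ for $e\in E_j$. The length of $y_{i(e)}$ is then comparable to $w_e=j^5$, uniformly in $e$.

Let $\bar y_i$ be the copy of $y_i$ in two new letters $\bar a,\bar b$, and put $z_e=y_{i(e)}\bar y_{i(e)}^{-1}$. The \emph{label} of a walk in $\Gamma$ is the product of the words $z_e^{\pm1}$ along it, with signs given by the direction of travel. Define
\[
G=\big\langle a,b,\bar a,\bar b\ \big|\ \text{labels of closed walks in }\Gamma\big\rangle .
\]
The substitution $\bar a\mapsto a$, $\bar b\mapsto b$ kills every $z_e$. It therefore defines a homomorphism from $G$ onto the free group on $a,b$, so $a$ and $b$ generate a free subgroup of rank two in $G$. Let $\mathcal E=G\times\{a,b,\bar a,\bar b\}$ be the edge set of the Cayley graph. Its $a$- and $b$-edges form disjoint copies of $\mathcal T$, one for each left coset of that subgroup.

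For $v\in V$, let $h_v\in G$ be the label of any walk from the base point to $v$. The relations make this well defined, and $h_{e^+}=h_{e^-}z_e$. Define
\[
\iota:\Big(\bigoplus_{g\in G}\ell_1(E,w)\Big)_{\ell_1}\longrightarrow\ell_1(\mathcal E)
\]
by sending the edge $e$ in the $g$-th summand to the flow of the walk that starts at $gh_{e^-}$ and reads $z_e$. This operator is bounded. After restriction to the $a$- and $b$-edges, the image of $(g,e)$ is the indicator of the path from $gh_{e^-}$ labelled $y_{i(e)}$. Different pairs $(g,e)$ give different paths. Applying Lemma~\ref{lem:tree} in each coset shows that $\iota$ has a bounded left inverse. Thus $\iota$ is an isomorphic embedding, and $\ell_1(\mathcal E)=\operatorname{ran}\iota\oplus W$ for some closed subspace $W$.

Let $Z_\Gamma\subseteq\ell_1(E,w)$ and $Z_G\subseteq\ell_1(\mathcal E)$ be the kernels given by Fact~\ref{fact}. Take a closed walk in $\Gamma$ based at $v$, and place its flow in the $g$-th summand. Then $\iota$ sends it to the flow of the corresponding relator read from $gh_v$. Every relator, read from any point of $G$, arises in this way.

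A word that is trivial in $G$ is freely equal to a product of conjugates of relators and their inverses. Free reduction does not change flows. So the flows of relators span a dense subspace of $Z_G$. Since $\iota$ is an isomorphic embedding, it follows that
\[
Z_G=\iota\Big(\Big(\bigoplus_{g\in G}Z_\Gamma\Big)_{\ell_1}\Big).
\]
The group $G$ is countably infinite, so Fact~\ref{fact} gives
\[
\F(G)\cong\ell_1(\mathcal E)/Z_G\cong\ell_1(\F(M_5))\oplus W .
\]
A complemented subspace of $\ell_1$ is finite-dimensional or isomorphic to $\ell_1$ \cite{Pel}. Since $\ell_1(\F(M_5))$ contains a complemented copy of $\ell_1$, it absorbs the summand $W$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Let $G$ be the group of Theorem~\ref{thm:group}. Its word metric is proper and left-invariant, so $\F(G)$ has the MAP by Theorem~\ref{thm:A} (or by \cite{Dalet}). It fails the $\pi$-property by Theorem~\ref{thm:nopi}.
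\end{proof}

\section{Problems and Notes}\label{sec:problems}

The compact space in Theorem~\ref{thm:C} is not homogeneous, and the group in Theorem~\ref{thm:B} is not compact. Our results therefore leave the following open.

\begin{question}
Does the free space over a compact group with a compatible left-invariant metric always have the $\pi$-property?
\end{question}

The group of Section~\ref{sec:group} is given by infinitely many relations and contains a nonabelian free subgroup. The construction uses both features.

\begin{question}
Does $\F(G)$ have a Schauder basis when $G$ is finitely presented? Does it when $G$ is finitely generated and amenable?
\end{question}

For Carnot groups, Theorem~\ref{thm:A} gives the MAP, but it does not decide the existence of a basis, which is asked in \cite[Question 2]{DK}.

\appendix
\section{On the random graph}\label{app}

\begin{proof}[Proof of Proposition~\ref{prop:random}]
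By the Borel--Cantelli lemma, it suffices to show that each property fails with a probability that is summable in $j$. Let $j$ be large, and write $N=N_j$, $D=D_j$ and $\lambda=\lambda_j$. Here $C$ denotes absolute constants.

\medskip\noindent(G1) The number of edges with a given head is binomial with mean at most $D$. It exceeds $6D$ with probability at most $2^{-6D}$. Take a union bound over the at most $2N$ vertices of $V_{j+1}$.

\medskip\noindent(G2) By summing over coordinates and integrating over level sets, it is enough to treat $f=1_A$ for $A\subseteq V_j\cup V_{j+1}$. Let $s$ and $s'$ be the densities of $A$ in the two levels. Passing to the complement if necessary, assume that $s+s'\le1$. We may also assume that $n=|A|\ge1$. The left side of (G2) is
\[
\alpha=s+s'-2ss'\ge(s+s')/2\ge n/(4N).
\]
The number of edges of $E_j$ with exactly one end in $A$ is a sum of independent indicators, with mean $\alpha ND\ge nD/4$. By Chernoff's bound, it is below half its mean with probability at most $e^{-nD/32}$. So (G2) fails with probability at most $\sum_{n\ge1}(3Ne^{-D/32})^n$, which is summable in $j$.

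\medskip\noindent(G3) Suppose that (G3) fails for a set $A$ of size $n\ge1$. Then all $nD$ heads lie in some $B\subseteq V_{j+1}$ with $|B|<n\sqrt D$ and $|B|\le N_{j+1}/2$. There are at most $(3N)^{2n\sqrt D}$ such pairs $(A,B)$, and for each the probability is at most $2^{-nD}$. Since $\log N=o(\sqrt D)$, the sum over $n$ is at most $2^{-D/2}$.

\medskip\noindent(G4) Fix $t$ and $1\le n\le ND^{-t/3}$. Let $q$ be the least integer greater than $(1+36/t)n$. The levels in question contain at most $3\lambda N$ vertices. A set of $n$ of them contains the tails of at most $2Dn$ edges. Each of these has its head in the set with probability at most $n/N$, independently. Put $\theta=2eDn/N$, so that $\theta\le D^{2-t/3}\le D^{-t/6}$. The probability that some set of size $n$ spans at least $q$ edges is at most
\[
\Big(\frac{3e\lambda N}n\Big)^n\binom{2Dn}q\Big(\frac nN\Big)^q\le(6e^2\lambda D)^n\theta^{q-n}\le D^{2n}\theta^{q-n}.
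\]
We have $q-n\ge\max(1,36n/t)\ge1/2+18n/t$. So the bound is at most $D^{-n}(2eDn/N)^{1/2}$. Summing over $n$ and $t$ gives at most $C\lambda N^{-1/2}=C\lambda_jj^{-3/2}$, which is summable.

\medskip\noindent(G5) Put $m=|E_j|=ND$ and $p=\lambda^{-10}$. There are at most $\exp(CN\lambda^8)$ choices of the data $(\rho,x,y,\sigma)$. For fixed data and $e\in J\subseteq E_j$, put
\[
Z_e(J)=\sigma(e^-)\Big[\sigma(e^+)\kappa^{\rho,J}_{x(e^-)}(y(e^+))-\Av_{z\in V_{j+1}}\sigma(z)\kappa^{\rho,J}_{x(e^-)}(y(z))\Big].
\]
We must bound $|\Av_eZ_e(\{e\})|$.

Fix $J$, and condition on the heads of all edges outside $J$. This determines the functions $\kappa^{\rho,J}_x$. The variables $Z_e(J)$, $e\in J$, are then independent, have mean zero, and are bounded by $2\rho\le2\lambda^4$. Hoeffding's inequality gives
\[
\mathbb P\Big(\Big|\sum_{e\in J}Z_e(J)\Big|>pm\lambda^{-2}\Big)\le2\exp(-m\lambda^{-32}/8)\le2\exp(-N\lambda^{18}/8).
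\]
Call $J$ \emph{bad} for $\Gamma$ if this event occurs for some choice of the data. By a union bound, each fixed $J$ is bad with probability at most $\exp(-N)$.

Now choose $J$ at random, independently of $\Gamma$, by including each edge of $E_j$ independently with probability $p$. By Fubini's theorem and Markov's inequality, all graphs outside an event of probability at most $\lambda^{16}\exp(-N)$ satisfy $\mathbb P_J(J\text{ is bad})\le\lambda^{-16}$. Fix such a graph. For every choice of the data,
\begin{equation}\label{eq:J}
\Big|p\sum_{e\in E_j}\mathbb E_J[Z_e(J)\mid e\in J]\Big|=\Big|\mathbb E_J\sum_{e\in J}Z_e(J)\Big|\le pm\lambda^{-2}+2\rho m\lambda^{-16}\le3pm\lambda^{-2}.
\end{equation}

It remains to replace $J$ by $\{e\}$. Let $e\in J$, and let $v,v'$ be vertices. If $\dist_{\{e\}}(v,v')\ge\rho$, then $\kappa_v^{\rho,J}(v')=\kappa_v^{\rho,e}(v')=0$. Otherwise, fix a shortest path from $v$ to $v'$ avoiding $e$. The two values agree unless $J$ meets that path, and given $e\in J$ this has probability at most $p\rho$. Hence
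\[
\big|\mathbb E_J[Z_e(J)\mid e\in J]-Z_e(\{e\})\big|\le2p\rho^2\le2\lambda^{-2}.
\]
Together with \eqref{eq:J}, this gives $|\Av_eZ_e(\{e\})|\le5\lambda^{-2}\le1/\lambda$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AM} R.~J. Aliaga and R.~Medina, \emph{Lipschitz extension and Lipschitz-free spaces over nets in normed spaces}, arXiv:2601.03131.

\bibitem{ALN} S.~Arora, L.~Lov\'asz, I.~Newman, Y.~Rabani, Y.~Rabinovich and S.~Vempala, \emph{Local versus global properties of metric spaces}, SIAM J. Comput. 41 (2012).

\bibitem{Cas} P.~G. Casazza, \emph{Approximation properties}, in Handbook of the Geometry of Banach Spaces, Vol.~I, North-Holland, 2001.

\bibitem{CD} M.~C\'uth and M.~Doucha, \emph{Projections in Lipschitz-free spaces induced by group actions}, arXiv:2104.11519.

\bibitem{Dalet} A.~Dalet, \emph{Free spaces over some proper metric spaces}, Mediterr. J. Math. 12 (2015).

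\bibitem{DK} M.~Doucha and P.~L. Kaufmann, \emph{Approximation properties in Lipschitz-free spaces over groups}, arXiv:2005.09785. Question numbers refer to the arXiv text.

\bibitem{Gartland} C.~Gartland, \emph{Hyperbolic metric spaces and stochastic embeddings}, Forum Math. Sigma 13 (2025).

\bibitem{Gluskin} E.~D. Gluskin, \emph{Finite-dimensional analogues of spaces without a basis}, Dokl. Akad. Nauk SSSR 261 (1981).

\bibitem{GK} G.~Godefroy and N.~J. Kalton, \emph{Lipschitz-free Banach spaces}, Studia Math. 159 (2003).

\bibitem{GO} G.~Godefroy and N.~Ozawa, \emph{Free Banach spaces and the approximation properties}, Proc. Amer. Math. Soc. 142 (2014).

\bibitem{Gromov} M.~Gromov, \emph{Random walk in random groups}, Geom. Funct. Anal. 13 (2003).

\bibitem{Kalton} N.~J. Kalton, \emph{Spaces of Lipschitz and H\"older functions and their applications}, Collect. Math. 55 (2004).

\bibitem{LP} G.~Lancien and E.~Perneck\'a, \emph{Approximation properties and Schauder decompositions in Lipschitz-free spaces}, J. Funct. Anal. 264 (2013).

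\bibitem{Man} P.~Mankiewicz, \emph{A superreflexive Banach space $X$ with $L(X)$ admitting a homomorphism onto the Banach algebra $C(\beta\N)$}, Israel J. Math. 65 (1989).

\bibitem{MN} M.~Mendel and A.~Naor, \emph{Expanders with respect to Hadamard spaces and random graphs}, Duke Math. J. 164 (2015).

\bibitem{Nov} M.~Novotn\'y, \emph{Some remarks on Schauder bases in Lipschitz free spaces}, arXiv:1905.13188.

\bibitem{OAI} OpenAI, \emph{A uniformly discrete counterexample to bounded approximation in Lipschitz-free spaces}, preprint, September 2026, github.com/openai/math.

\bibitem{Pel} A.~Pe{\l}czy\'nski, \emph{Projections in certain Banach spaces}, Studia Math. 19 (1960).

\bibitem{Rips} E.~Rips, \emph{Subgroups of small cancellation groups}, Bull. London Math. Soc. 14 (1982).

\bibitem{Szarek} S.~J. Szarek, \emph{A Banach space without a basis which has the bounded approximation property}, Acta Math. 159 (1987).

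\bibitem{Tao} T.~Tao, \emph{Hilbert's Fifth Problem and Related Topics}, Graduate Studies in Mathematics 153, Amer. Math. Soc., 2014.

\bibitem{Weaver} N.~Weaver, \emph{Lipschitz Algebras}, 2nd ed., World Scientific, 2018.

\end{thebibliography}
\end{document}
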